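\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem*{corintro}{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setting}[theorem]{Setting}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\kk}{\mathbf{k}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\rHC}{\overline{\operatorname{HC}}}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\HC}{HC}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
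\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Pot}{Pot}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\sg}{sg}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\add}{add}

\title[The Jacobian Correspondence]{The Jacobian Correspondence and the recognition of cluster categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Over an algebraically closed field of characteristic zero, we establish a bijection between Jacobi-finite quivers with potential and Iwanaga--Gorenstein algebras of dimension at most one whose singularity category is equipped with a $3$-Calabi--Yau structure. In particular, among such Iwanaga--Gorenstein algebras, being Jacobian is invariant under derived equivalence. We apply the bijection to Amiot's recognition problem for cluster categories. Every gradable endomorphism algebra of a cluster tilting object in an algebraic $2$-Calabi--Yau category is Jacobian, with no Calabi--Yau assumption on the enhancement. On the other hand, a Jacobian algebra does not determine its cluster category: over the complex numbers, a single algebra of dimension $216$ arises from a continuum of inequivalent ones.
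\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Throughout, $\kk$ is an algebraically closed field of characteristic zero. The Derived Auslander--Iyama Correspondence of Jasso and Muro~\cite{JM} recovers an algebraic triangulated category from the endomorphism algebra of a $d\ZZ$-cluster tilting object and an invertible bimodule. For $d=2$, its main examples are the cluster categories $\C(Q,W)$ of quivers with potential~\cite{Ami09,DWZ08} whose Jacobian algebra is self-injective. Most Jacobian algebras are not self-injective. Our first theorem says which algebras are Jacobian, and which additional datum recovers the potential.

\begin{thmintro}[Jacobian Correspondence]\label{thm:A}
There is a bijective correspondence between the following:
\begin{enumerate}
\item Right equivalence classes of reduced Jacobi-finite quivers with potential $(Q,W)$.
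\item Isomorphism classes of pairs $(\Lambda,\zeta)$ consisting of
\begin{enumerate}
\item a basic finite-dimensional algebra $\Lambda$ that is Iwanaga--Gorenstein of dimension at most $1$, and
\item a stable Calabi--Yau structure $\zeta\in\rHC_2(\Lambda)$.
\end{enumerate}
\end{enumerate}
The algebra $\Lambda$ attached to $(Q,W)$ is its Jacobian algebra.
\end{thmintro}

Here $\rHC_2(\Lambda)$ is reduced cyclic homology. A Hochschild class $\eta\in\HH_3(\Lambda)$ defines traces $\Ext^3_\Lambda(M,M)\to\kk$. We call $\zeta$ a \emph{stable Calabi--Yau structure} if the traces defined by its image under Connes' operator make the singularity category $\sg(\Lambda)$ into a $3$-Calabi--Yau category (Definition~\ref{def:CY}).

Keller and Reiten proved that endomorphism algebras of cluster tilting objects in $2$-Calabi--Yau categories have Gorenstein dimension at most $1$ and are stably $3$-Calabi--Yau~\cite{KR07}. Theorem~\ref{thm:A} is a converse. An earlier converse, due to Amiot and Oppermann~\cite{AO14}, characterises higher preprojective algebras among graded algebras. Theorem~\ref{thm:A} requires no grading. Its injectivity is a form of the noncommutative Mather--Yau theorem of Hua and Zhou~\cite{HZ}.

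Let us call $(\C,T)$ a \emph{$2$-Calabi--Yau pair} if $\C$ is an algebraic $2$-Calabi--Yau triangulated category, with finite-dimensional morphism spaces and split idempotents, and $T\in\C$ is a basic $2$-cluster tilting object. Amiot conjectured that every such $\C$ is the cluster category of a quiver with potential. The recognition problem that she raised~\cite{Ami08,Ami11} has two parts:
\begin{enumerate}
\item[(Q1)] Is $\End_\C(T)$ a Jacobian algebra?
\item[(Q2)] If $\End_\C(T)$ is the Jacobian algebra of $(Q,W)$, is $\C$ equivalent to $\C(Q,W)$?
\end{enumerate}
The answer to (Q2) is affirmative when $Q$ is acyclic~\cite{KR08} and when the Jacobian algebra is self-injective~\cite{JM}. The answer to (Q1) is negative in positive characteristic~\cite{Lad14}. Keller and Liu~\cite{KL23}, building on~\cite{VdB15}, prove Amiot's conjecture under the assumption that a pseudo-compact enhancement of $\C$ carries a right $2$-Calabi--Yau structure. The next theorem makes no such assumption.

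We call an algebra \emph{gradable} if it has a presentation $\kk Q/I$ with a $\ZZ$-grading on the arrows for which $I$ is homogeneous and every non-trivial oriented cycle has positive degree. Every positively graded algebra is gradable.

\begin{thmintro}\label{thm:B}
Let $(\C,T)$ be a $2$-Calabi--Yau pair such that $\Lambda=\End_\C(T)$ is gradable. The following statements hold:
\begin{enumerate}
\item The algebra $\Lambda$ is the Jacobian algebra of a reduced quiver with potential $(Q,W)$.
\item The pair $(Q,W)$ is unique up to right equivalence.
\item If $\Lambda$ is self-injective, then $\C\simeq\C(Q,W)$ as triangulated categories.
\end{enumerate}
\end{thmintro}

In general, the structure $\zeta$ in Theorem~\ref{thm:A} is not determined by $\Lambda$, and the triangulated category can detect the difference. This gives a negative answer to (Q2).

\begin{thmintro}\label{thm:C}
There are a quiver $Q$ with six vertices, without loops or $2$-cycles, and potentials $W_t$, $t\in\kk^\times$, with the following properties:
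\begin{enumerate}
\item All the $W_t$ have the same Jacobian algebra, of dimension $216$.
\item If $s\neq t$, no triangle equivalence $\C(Q,W_s)\simeq\C(Q,W_t)$ matches the canonical cluster tilting objects.
\item For each $t$, there are at most countably many $s$ such that $\C(Q,W_s)$ and $\C(Q,W_t)$ are equivalent as triangulated categories.
\end{enumerate}
In particular, if $\kk$ is uncountable, one Jacobian algebra arises from $|\kk|$ pairwise inequivalent cluster categories.
\end{thmintro}

Thus, self-injectivity cannot be removed from the recognition theorem for cluster categories in~\cite{JM}. This holds even among categories that have a Calabi--Yau enhancement.

We neither prove nor disprove Amiot's conjecture in general. Question (Q2) is settled here, but (Q1) remains open for non-gradable algebras. In Remark~\ref{rmk:open} we reduce it to a question about the map $\HH_3(\Lambda)\to\HC_3(\Lambda)$.

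\subsection*{Applications}

Cyclic homology is functorial with respect to bimodules, whereas presentations by quivers and relations are not. Hence Theorem~\ref{thm:A} allows one to move potentials between algebras.

\begin{corintro}[Corollary~\ref{cor:derived}]
A basic Iwanaga--Gorenstein algebra of dimension at most $1$ that is derived equivalent to a finite-dimensional Jacobian algebra is Jacobian. Among basic self-injective algebras, being Jacobian is also invariant under stable equivalences of Morita type.
\end{corintro}

For the derived equivalences given by certain mutations of self-injective quivers with potential, this goes back to Mizuno~\cite{Miz15}.

\subsection*{Outline of the proofs and structure of the article}

Let $\Lambda=\kk Q/I$. In Section~\ref{sec:HH} we represent a class in $\HH_3(\Lambda)$ by a family of relations $(r_a)$, indexed by the arrows, such that $\sum_a[a,r_a]\in I^2$. If the class is non-degenerate, these relations generate $I$. In Section~\ref{sec:HC} we use a formula of Quillen, according to which the class comes from cyclic homology precisely when the $r_a$ can be taken to be the derivatives of a potential. This leads to Theorem~\ref{thm:A}.

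In Section~\ref{sec:pairs} we attach a non-degenerate Hochschild class to every $2$-Calabi--Yau pair. When $\Lambda$ is gradable, an Euler homotopy corrects it to a potential, which proves Theorem~\ref{thm:B}. In Section~\ref{sec:example} we join two copies of the Markov quiver by an arrow and rescale the potential on one copy. The Jacobian algebra does not change, but the ratio of two Toda brackets recovers the scalar. This proves Theorem~\ref{thm:C}.

\subsection*{Conventions}

Categories and functors are $\kk$-linear, and $D$ denotes the $\kk$-linear dual. Modules over finite-dimensional algebras are finite-dimensional right modules. Paths are composed from left to right, and an arrow $a$ goes from $s(a)$ to $t(a)$. The cyclic derivative of a cycle is
\[
\partial_a(a_1\cdots a_m)=\sum_{a_i=a}a_{i+1}\cdots a_ma_1\cdots a_{i-1}.
\]
Potentials, Jacobian algebras and Ginzburg DG algebras are taken in their completed versions~\cite{DWZ08,KY11}. A potential is \emph{reduced} if it only involves cycles of length at least $3$. Right equivalences may relabel the vertices. A triangulated category is \emph{$2$-Calabi--Yau} if its Serre functor is isomorphic to $[2]$ as an exact functor.

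\section{Non-degenerate Hochschild classes}\label{sec:HH}

\begin{setting}\label{set:algebra}
We fix a finite quiver $Q$ with path algebra $F=\kk Q$ and arrow ideal $\m$, and an ideal $I$ such that $\m^N\subseteq I\subseteq\m^2$ for some $N$. We let $\Lambda=F/I$. We write $\ell=\kk Q_0$, and $V$ for the $\ell$-bimodule spanned by the arrows.
\end{setting}

\subsection{Traces and the singularity category}

For modules $M$ and $N$, let $H(M,N)$ be the $\Lambda$-bimodule $\Hom_\kk(M,N)$. We compose these linear maps from left to right. Recall that
\[
\Ext^n_\Lambda(M,N)=\HH^n(\Lambda,H(M,N)),\qquad \HH^n(\Lambda,D\Lambda)=D\HH_n(\Lambda).
\]
The bimodule map
\[
\tr_M\colon H(M,M)\longrightarrow D\Lambda,\qquad f\longmapsto\bigl(\lambda\mapsto\tr(f\lambda)\bigr),
\]
therefore turns a class $\eta\in\HH_3(\Lambda)$ into a linear form $t^\eta_M\colon\Ext^3_\Lambda(M,M)\to\kk$. Evaluating $t^\eta_M$ on Yoneda products, we obtain pairings
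\[
\langle-,-\rangle_\eta\colon\Ext^1_\Lambda(M,N)\times\Ext^2_\Lambda(N,M)\longrightarrow\kk.
\]

\begin{definition}\label{def:nondeg}
The class $\eta$ is \emph{non-degenerate} if, for all modules $M$ and $N$, the induced map $\Ext^2_\Lambda(N,M)\to D\Ext^1_\Lambda(M,N)$ is injective.
\end{definition}

We use the following facts from~\cite{Buc21}. Suppose that $\Lambda$ is Iwanaga--Gorenstein of dimension at most $1$. Then $\sg(\Lambda)$ has finite-dimensional morphism spaces and each of its objects is isomorphic to a module. Moreover, the map
\begin{equation}\label{eq:Tate}
\Ext^n_\Lambda(M,N)\longrightarrow\Hom_{\sg(\Lambda)}(M,N[n])
\end{equation}
is bijective for $n\geq2$ and surjective for $n=1$. Since it is bijective for $n=3$, the pairing above descends to a pairing
\begin{equation}\label{eq:sgpairing}
\Hom_{\sg(\Lambda)}(M,N[1])\times\Hom_{\sg(\Lambda)}(N,M[2])\longrightarrow\kk.
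\end{equation}

\begin{proposition}\label{prop:Gorenstein}
For $\eta\in\HH_3(\Lambda)$, the following statements are equivalent:
\begin{enumerate}
\item The class $\eta$ is non-degenerate.
\item The algebra $\Lambda$ is Iwanaga--Gorenstein of dimension at most $1$, and all the pairings \eqref{eq:sgpairing} are perfect.
\end{enumerate}
\end{proposition}

\begin{proof}
The implication (2)$\Rightarrow$(1) follows from the properties of \eqref{eq:Tate}.

Suppose that $\eta$ is non-degenerate. Taking $M=\Lambda$ gives $\Ext^2_\Lambda(-,\Lambda)=0$, and taking $N=D\Lambda$ gives $\Ext^2_\Lambda(D\Lambda,-)=0$. This is the Gorenstein condition. The pairings \eqref{eq:sgpairing} have zero right kernel, so
\[
\dim\Hom_{\sg(\Lambda)}(N,M[2])\leq\dim\Hom_{\sg(\Lambda)}(M,N[1])
\]
for all objects $M,N\in\sg(\Lambda)$. Replacing $(M,N)$ by $(N,M[1])$ gives the opposite inequality. Hence the pairings are perfect.
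\end{proof}

\subsection{Hochschild classes as families of relations}

The presentation of $\Lambda$ gives the standard exact sequence of bimodules
\begin{equation}\label{eq:resolution}
0\longrightarrow I/I^2\longrightarrow\Lambda\otimes_\ell V\otimes_\ell\Lambda\longrightarrow\Lambda\otimes_\ell\Lambda\longrightarrow\Lambda\longrightarrow0,
\end{equation}
whose two middle terms are projective. Let $\theta\in\HH^2(\Lambda,I/I^2)$ be its class. The cap product with $\theta$ is an isomorphism
\[
\HH_3(\Lambda)\stackrel{\sim}{\longrightarrow}\HH_1(\Lambda,I/I^2).
\]
The bimodule of differentials of $\Lambda$ over $\ell$ is generated by the $da$, $a\in Q_1$. Hence every class in the target is represented by a cycle $\sum_ar_a\,da$, where
\begin{equation}\label{eq:cycle}
r_a\in e_{t(a)}Ie_{s(a)},\qquad\sum_a(ar_a-r_aa)\in I^2.
\end{equation}
Conversely, a family $r=(r_a)$ as in \eqref{eq:cycle} defines a class $[r]\in\HH_3(\Lambda)$.

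For a $\Lambda$-bimodule $H$, let $\Der(H)$ be the space of derivations $F\to H$ that vanish on $\ell$. Such a derivation is freely determined by its values $\delta(a)\in e_{s(a)}He_{t(a)}$. By \eqref{eq:resolution}, restriction to $I$ gives a map
\[
\Der(H)\longrightarrow\Hom_{\Lambda^e}(I/I^2,H)
\]
with cokernel $\HH^2(\Lambda,H)$, and every class in $\HH^1(\Lambda,H)$ is represented by an element of its kernel.

Let $x\in\Ext^1_\Lambda(M,N)$ be represented by $\delta\in\Der(H(M,N))$, and let $y\in\Ext^2_\Lambda(N,M)$ be represented by $\rho\colon I/I^2\to H(N,M)$. Then $y=\rho_*\theta$. The compatibility of cup and cap products gives, up to a fixed sign,
\begin{equation}\label{eq:formula}
\langle x,y\rangle_{[r]}=\sum_a\tr\bigl(\delta(a)\rho(r_a)\bigr).
\end{equation}

We say that a family of elements of $I$ \emph{generates $I$ locally} if it spans $I/(\m I+I\m)$. By Nakayama's Lemma, it then generates the bimodule $I/I^2$. It also generates the closure of $I$ in the complete path algebra as a closed ideal.

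\begin{proposition}\label{prop:generate}
The following statements hold:
\begin{enumerate}
\item If $[r]$ is non-degenerate, then the $r_a$ generate $I$ locally.
\item Let $W\in F$ be a potential whose derivatives lie in $I$ and generate $I$ locally. Then the class $[\partial W]=[(\partial_aW)_a]$ is non-degenerate.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $M$ and $N$ be simple. Since $I\subseteq\m^2$, every derivation with values in $H(N,M)$ vanishes on $I$. Thus, as $M$ and $N$ vary, the spaces $\Ext^2_\Lambda(N,M)$ make up the dual of $I/(\m I+I\m)$. By \eqref{eq:formula} and non-degeneracy, a linear form on this quotient that kills all the $r_a$ is zero.

(2) The class is defined because $\sum_a[a,\partial_aW]=0$. For $\delta\in\Der(H(M,N))$ and $\delta'\in\Der(H(N,M))$ we have
\begin{equation}\label{eq:Hessian}
\sum_a\tr\bigl(\delta(a)\,\delta'(\partial_aW)\bigr)=\sum_a\tr\bigl(\delta'(a)\,\delta(\partial_aW)\bigr).
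\end{equation}
Indeed, both sides are the sum over all ways of applying $\delta$ to one letter of $W$ and $\delta'$ to another.

Suppose that $\rho\colon I/I^2\to H(N,M)$ pairs to zero with $\Ext^1_\Lambda(M,N)$. A derivation $\delta$ vanishes on $I$ as soon as it kills all the $\partial_aW$. Hence the linear form
\[
\delta\longmapsto\sum_a\tr\bigl(\delta(a)\rho(\partial_aW)\bigr)
\]
on $\Der(H(M,N))$ factors through $\delta\mapsto(\delta(\partial_aW))_a$. It therefore equals the right-hand side of \eqref{eq:Hessian} for some $\delta'$. Comparing with the left-hand side, we get $\rho(\partial_aW)=\delta'(\partial_aW)$ for all $a$. Thus $\rho$ is the restriction of $\delta'$, and its class in $\Ext^2_\Lambda(N,M)$ is zero.
\end{proof}

\section{Stable Calabi--Yau structures}\label{sec:HC}

We remain in Setting~\ref{set:algebra}.

\subsection{Reminder on cyclic homology}

Let $\rHC_2(\Lambda)$ be the kernel of $\HC_2(\Lambda)\to\HC_2(\Lambda/\rad\Lambda)$. It is a complement of $\HC_2(\ell)$, on which Connes' operator $B\colon\HC_2(\Lambda)\to\HH_3(\Lambda)$ vanishes.

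\begin{definition}\label{def:CY}
A \emph{stable Calabi--Yau structure} on $\Lambda$ is a class $\zeta\in\rHC_2(\Lambda)$ such that $B\zeta$ is non-degenerate.
\end{definition}

This definition does not involve the presentation of $\Lambda$. To compute with it, set
\[
\Pot(I)=\frac{\{W\in\m\mid\partial_aW\in I\text{ for all }a\}}{I^2+[F,F]}.
\]
The denominator lies in the numerator, since $\partial_a(I^2)\subseteq I$. Cuntz and Quillen identify the Hodge tower of $\Lambda$ with the $I$-adic tower of the $X$-complex of the quasi-free algebra $F$. We need the following low-degree part of their theorem.

\begin{theorem}[{\cite{Qui89}, \cite[\S\S6--7]{CQ95}}]\label{thm:CQ}
There is an isomorphism
\[
\rHC_2(\Lambda)\cong\Pot(I),
\]
natural with respect to morphisms of presentations. Under it, $B$ sends $[W]$ to $[\partial W]$, up to a fixed non-zero constant.
\end{theorem}

The space $\Pot(I)$ only depends on $F$ modulo a power of $\m$. Hence we may compute it with complete path algebras and continuous morphisms whenever convenient.

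\subsection{Proof of Theorem~\ref{thm:A}}

We need the following version of Tougeron's finite determinacy argument; compare~\cite{HZ}. In the lemma, $\m$ is the arrow ideal of the complete path algebra and $K$ is the closure of its commutator subspace.

\begin{lemma}\label{lem:determinacy}
Let $W$ and $W'$ be reduced potentials on $Q$. Suppose that the closed Jacobian ideal $I$ of $W$ has finite codimension and that $W'-W\in I^2+K$. Then $W$ and $W'$ are right equivalent.
\end{lemma}

\begin{proof}
Set
\[
D_n=\sum_{p+q=n}\m^pI\m^q,\qquad E_n=ID_n+K.
\]
These subspaces contain powers of $\m$, so they are open and closed. We have $W'-W\in E_0$.

Suppose that $W'-W\in E_n$. The derivatives of $W$ generate $I$ modulo every power of $\m$. After rotating cycles, we can therefore write
\[
W'-W\equiv\sum_a\delta_a\,\partial_aW\pmod{E_{n+1}},\qquad\delta_a\in e_{s(a)}D_ne_{t(a)}.
\]
Let $\varphi$ be the automorphism given by $a\mapsto a+\delta_a$. It is the identity modulo $I$, so $\varphi(I)=I$. By~\cite[Prop.~3.7]{DWZ08}, the Jacobian ideal of $\varphi(W)$ is again $I$.

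Modulo $K$, the difference $\varphi(W)-W-\sum_a\delta_a\partial_aW$ is a convergent sum of products with at least two factors in $D_n$. Since $W$ is reduced, each product has a further factor in $\m$, and so it lies in $E_{n+1}$. Hence $W'-\varphi(W)\in E_{n+1}$, and we may repeat the argument with $\varphi(W)$ in place of $W$.

As $D_n\subseteq\m^{n+2}$, the composites of these automorphisms converge. The limit takes $W$ to $W'$ modulo $\bigcap_nE_n=K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
\emph{The map is well defined.} Let $(Q,W)$ be reduced and Jacobi-finite, with Jacobian algebra $\Lambda=F/I$. Truncating $W$ at a sufficiently large length changes neither its class in $\Pot(I)$ nor its derivatives modulo $I^2$. By Proposition~\ref{prop:generate}(2) and Theorem~\ref{thm:CQ}, the class $\zeta=[W]$ is a stable Calabi--Yau structure. By Proposition~\ref{prop:Gorenstein}, $\Lambda$ is Iwanaga--Gorenstein of dimension at most $1$. Right equivalences induce isomorphisms of pairs by the naturality in Theorem~\ref{thm:CQ}.

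\emph{The map is surjective.} Given $(\Lambda,\zeta)$, choose a presentation as in Setting~\ref{set:algebra} and a potential $W$ that represents $\zeta$. Since $\partial_aW\in I\subseteq\m^2$ and $\kk$ has characteristic zero, $W$ is reduced. By Proposition~\ref{prop:generate}(1), its derivatives generate $I$ locally. Thus $\Lambda$ is the Jacobian algebra of $(Q,W)$.

\emph{The map is injective.} Suppose that $(Q,W)$ and $(Q',W')$ give isomorphic pairs. Inner automorphisms act trivially on cyclic homology, so we may assume that the isomorphism matches the vertex idempotents. It lifts to a continuous morphism $\varphi$ of complete path algebras. This morphism is invertible, because it is invertible on $\m/\m^2$. The potentials $\varphi(W)$ and $W'$ have the same Jacobian ideal $I'$ and the same class in $\Pot(I')$. Lemma~\ref{lem:determinacy} concludes the proof.
\end{proof}

\subsection{Transfer of structures}

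\begin{proposition}\label{prop:transfer}
Let $\Lambda$ be a finite-dimensional Jacobian algebra, and let $\Lambda'$ be a basic Iwanaga--Gorenstein algebra of dimension at most $1$. Let $Y$ be a finite-dimensional $\Lambda'$-$\Lambda$-bimodule that is projective on each side. If $G=-\otimes_{\Lambda'}Y$ induces a fully faithful functor $\sg(\Lambda')\to\sg(\Lambda)$, then $\Lambda'$ is Jacobian.
\end{proposition}

\begin{proof}
Write the left $\Lambda'$-module $Y$ as the image of an idempotent matrix $e\in M_n(\Lambda')$. The action of $\Lambda$ is then an algebra map $f\colon\Lambda\to eM_n(\Lambda')e$. The functor $G$ sends $M$ to $M^ne$, with scalars restricted along $f$.

Composing $f_*$ with the generalised trace gives maps $Y_*$ from the Hochschild and cyclic homology of $\Lambda$ to those of $\Lambda'$, and these commute with $B$ \cite[\S\S1.2, 2.2]{Lod98}. It follows from the definitions that
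\[
\langle x,y\rangle_{Y_*\eta}=\langle Gx,Gy\rangle_\eta .
\]

Let $\zeta$ be a stable Calabi--Yau structure on $\Lambda$, which exists by Theorem~\ref{thm:A}. The pairings \eqref{eq:sgpairing} of $B\zeta$ are perfect and $G$ is fully faithful on singularity categories. Hence the pairings of $Y_*B\zeta=BY_*\zeta$ are perfect too. By Proposition~\ref{prop:Gorenstein}, the reduced part of $Y_*\zeta$ is a stable Calabi--Yau structure on $\Lambda'$. Theorem~\ref{thm:A} now applies.
\end{proof}

\begin{corollary}\label{cor:derived}
Let $\Lambda$ be a finite-dimensional Jacobian algebra and $\Lambda'$ a basic finite-dimensional algebra. Then $\Lambda'$ is Jacobian in each of the following cases:
\begin{enumerate}
\item $\Lambda'$ is Iwanaga--Gorenstein of dimension at most $1$ and is derived equivalent to $\Lambda$.
\item Both algebras are self-injective and they are stably equivalent of Morita type.
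\end{enumerate}
\end{corollary}

\begin{proof}
In case (2), a bimodule $Y$ as in Proposition~\ref{prop:transfer} exists by definition. In case (1), there is a two-sided tilting complex~\cite{Ric91}. By~\cite{Wan15}, it yields a bimodule that is projective on each side and induces an equivalence of singularity categories.
\end{proof}

\section{Calabi--Yau pairs}\label{sec:pairs}

\subsection{The Hochschild class of a pair}

\begin{setting}
We fix a $2$-Calabi--Yau pair $(\C,T)$ and let $\Lambda=\End_\C(T)$. We write $\C$ as the stable category of a small Frobenius exact category with split idempotents, and let $\M$ be the preimage of $\add T$ in that category.
\end{setting}

Restriction along $\pi\colon\M\to\add T$ identifies $\Lambda$-modules with $\M$-modules that vanish on the projective-injective objects. This vanishing condition is closed under extensions. Therefore $\pi^*$ is bijective on $\Ext^1$ and injective on $\Ext^2$.

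We use the following theorem of Keller and Reiten.

\begin{theorem}[{\cite[\S4]{KR07}}]\label{thm:KR}
Every $\Lambda$-module has projective dimension at most $3$ over $\M$. Moreover, there are linear forms $\Tr_M\colon\Ext^3_\M(M,M)\to\kk$, for $M$ a $\Lambda$-module, such that the pairings
\[
\Ext^p_\M(M,N)\times\Ext^{3-p}_\M(N,M)\longrightarrow\Ext^3_\M(M,M)\xrightarrow{\ \Tr_M\ }\kk
\]
are perfect, and the resulting dualities are natural in the $\Lambda$-modules $M$ and $N$.
\end{theorem}

This is a statement about one-sided modules. Since $3$ is the top degree, it can be promoted to bimodules.

\begin{proposition}\label{prop:class}
There is a non-degenerate class $\eta\in\HH_3(\Lambda)$.
\end{proposition}

\begin{proof}
For a finite-dimensional $\Lambda$-bimodule $L$, let $h(L)=\HH^3(\M,L)$ be the Hochschild--Mitchell cohomology of $\M$ with coefficients in $L$. We have
\[
\HH^n(\M,H(M,N))=\Ext^n_\M(M,N).
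\]
Every simple bimodule is of the form $H(M,N)$. Hence $\HH^4(\M,L)=0$ for all $L$, and $h$ is right exact.

Theorem~\ref{thm:KR} gives isomorphisms
\begin{equation}\label{eq:h}
Dh(H(M,N))\cong\Hom_\Lambda(N,M)\cong\Hom_{\Lambda^e}(H(M,N),D\Lambda),
\end{equation}
natural in $M$ and $N$. For $M=N$, they match $\Tr_M$ with the identity of $M$ and with $\tr_M$.

The bimodule $H(D\Lambda,\Lambda)$ is free of rank one. Its endomorphisms are sums of maps induced by endomorphisms of $D\Lambda$ and of $\Lambda$. So \eqref{eq:h} is natural on free bimodules. As both functors are left exact, it extends uniquely to a natural isomorphism
\[
Dh\cong\Hom_{\Lambda^e}(-,D\Lambda).
\]
This extension agrees with \eqref{eq:h} on every $H(M,N)$. To see this, choose a monomorphism $M\to M'$ into an injective module and an epimorphism $N'\to N$ from a projective module. Then use naturality with respect to the epimorphism $H(M',N')\to H(M,N)$, whose source is projective.

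Let $\tau\colon h(D\Lambda)\to\kk$ correspond to the identity of $D\Lambda$. By naturality, $\tau\circ h(\tr_M)=\Tr_M$. Define $\eta$ to be the composite
\[
D\HH_3(\Lambda)=\HH^3(\Lambda,D\Lambda)\xrightarrow{\ \pi^*\ }h(D\Lambda)\xrightarrow{\ \tau\ }\kk .
\]
Then $t^\eta_M=\Tr_M\circ\pi^*$. If $y\in\Ext^2_\Lambda(N,M)$ is non-zero, then so is $\pi^*y$. It therefore pairs non-trivially with some element of $\Ext^1_\M(M,N)=\Ext^1_\Lambda(M,N)$. Thus $\eta$ is non-degenerate.
\end{proof}

\subsection{Gradable algebras}

In this subsection, $\Lambda=F/I$ is any algebra as in Setting~\ref{set:algebra}. We assume that the arrows have degrees $|a|\in\ZZ$ for which $I$ is homogeneous and all non-trivial cycles have positive degree. The next proof uses the Euler homotopy, which plays the same role for Calabi--Yau algebras in~\cite{Boc08,VdB15}.

\begin{proposition}\label{prop:Euler}
Let $(r_a)$ satisfy \eqref{eq:cycle}. There is a potential $W\in F$ such that
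\[
\partial_aW\equiv r_a\pmod{\m I+I\m}\qquad\text{for all }a.
\]
\end{proposition}

\begin{proof}
The ideals $I$ and $I^2$ are homogeneous, and the claim is additive in $(r_a)$. Hence we may assume that all the $ar_a$ are homogeneous of the same degree $n>0$. Let
\[
W=\frac1n\sum_b|b|\,br_b,\qquad s=\sum_b(br_b-r_bb)\in I^2 .
\]
Define a weighted derivative on cycles by
\[
\sigma_a(a_1\cdots a_m)=\sum_{a_i=a}|a_1\cdots a_i|\;a_{i+1}\cdots a_ma_1\cdots a_{i-1}.
\]

Let $bp$ be a cycle of degree $n$, where $b$ is an arrow, and compare it with $pb$. The weight of each letter of $p$ is larger in $bp$ by $|b|$. The weight of the displayed letter $b$ is $|b|$ in $bp$ and $n$ in $pb$. Hence
\[
\sigma_a(bp-pb)=|b|\,\partial_a(bp)-n\,\delta_{ab}\,p ,
\]
where $\delta_{ab}$ is the Kronecker symbol. Summing these identities, we obtain
\[
\sigma_a(s)=n(\partial_aW-r_a).
\]

It remains to show that $\sigma_a(s)\in\m I+I\m$. The element $s$ is a sum of cycles $xy$ with $x,y\in I$ homogeneous. The terms of $\sigma_a(xy)$ that come from a letter of $x$ are multiples of products $x''yx'$, where $x'ax''$ is a path occurring in $x$. As $x\in\m^2$, the paths $x'$ and $x''$ are not both trivial. So these terms lie in $\m I+I\m$. The terms that come from a letter of $y$ are multiples of products $y''xy'$, because $x$ is homogeneous. They lie in $\m I+I\m$ for the same reason.
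\end{proof}

The following uniqueness statement is close to the results of~\cite{HZ} on quasi-homogeneous potentials. We include its short proof.

\begin{proposition}\label{prop:orbit}
Any two stable Calabi--Yau structures on $\Lambda$ differ by an automorphism of $\Lambda$.
\end{proposition}

\begin{proof}
The algebraic group of automorphisms of $\Lambda$ that fix $\ell$ acts linearly on the finite-dimensional space $\Pot(I)$. Its Lie algebra consists of the derivations of $\Lambda$ that vanish on $\ell$. Two non-empty open subsets of a vector space meet, so it suffices to prove that the orbit of any stable Calabi--Yau structure $[W]$ is open. We do so by showing that every $[W']\in\Pot(I)$ is tangent to this orbit.

Let $W'_n$ be the component of $W'$ of degree $n>0$. Its derivatives lie in $I$, and
\[
nW_n'\equiv\sum_a|a|\,a\,\partial_aW'_n\pmod{[F,F]}.
\]
Hence $W'\in I+[F,F]$. By Proposition~\ref{prop:generate}(1), the $\partial_aW$ generate $I/I^2$. It follows that there is a derivation $\delta$ of $F$, vanishing on $\ell$, such that
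\[
W'\equiv\sum_a\delta(a)\,\partial_aW\equiv\delta(W)\pmod{I^2+[F,F]}.
\]

By the chain rule, $\partial_a(\delta W)-\delta(\partial_aW)$ lies in the ideal generated by the derivatives of $W$. Since $\partial_a(\delta W)\in I$, we get $\delta(\partial_aW)\in I$. Also $\delta(I^2)\subseteq I$, and therefore $\delta(I)\subseteq I$. Thus $\delta$ descends to $\Lambda$, and it sends $[W]$ to $[W']$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
(1) Choose a graded presentation $\Lambda=F/I$. Proposition~\ref{prop:class} gives a non-degenerate class $[r]$. By Proposition~\ref{prop:generate}(1), the $r_a$ generate $I$ locally. The same is then true of the derivatives of the potential $W$ given by Proposition~\ref{prop:Euler}. Hence $W$ is reduced and its Jacobian algebra is $\Lambda$.

(2) This follows from Theorem~\ref{thm:A} and Proposition~\ref{prop:orbit}.

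(3) Both $(\C,T)$ and $\C(Q,W)$, with its canonical cluster tilting object, are $2$-Calabi--Yau pairs with endomorphism algebra $\Lambda$. As $\Lambda$ is self-injective, both cluster tilting objects are $2\ZZ$-cluster tilting~\cite[Prop.~3.6]{IO13}. By~\cite[Thm.~A]{JM}, such a pair is determined up to triangle equivalence by $\Lambda$ and the invertible bimodule $\C(T,T[-2])$. In both cases this bimodule is the inverse of $\C(T,T[2])\cong D\Lambda$.
\end{proof}

\begin{remark}\label{rmk:open}
By Connes' exact sequence, the image of $B$ is the kernel of $\HH_3(\Lambda)\to\HC_3(\Lambda)$. So Theorem~\ref{thm:A} says that a basic algebra is Jacobian if and only if this kernel contains a non-degenerate class. Together with Proposition~\ref{prop:class}, it follows that (Q1) also has an affirmative answer whenever $\HC_3(\Lambda)=0$.

In general, (Q1) asks whether a family \eqref{eq:cycle} that comes from a $2$-Calabi--Yau pair can be traded for the derivatives of a potential. Such a family is a noncommutative analogue of an almost closed $1$-form. The corresponding commutative question has a negative answer~\cite{PT14}.
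\end{remark}

\section{Cluster categories with the same Jacobian algebra}\label{sec:example}

\subsection{The Markov algebra}

The Markov quiver has vertices $1,2,3$ and arrows
\[
a_1,a_2\colon1\to2,\qquad b_1,b_2\colon2\to3,\qquad c_1,c_2\colon3\to1.
\]
Let $A$ be the Jacobian algebra of the potential
\[
S=a_1b_1c_1+a_2b_2c_2+a_1b_2c_1a_2b_1c_2
\]
of the once-punctured torus. Call a path \emph{alternating} if the indices of its arrows alternate. By~\cite{Lad12}, each $e_iA$ has a basis consisting of $e_i$, the ten alternating paths of lengths $1,\dots,5$ that start at $i$, and one alternating cycle of length $6$. In particular, $\dim A=36$ and $\rad^7A=0$.

The exchange of the indices $1$ and $2$ preserves $S$ up to cyclic equivalence. We denote the induced automorphism by $\iota$.

\begin{lemma}\label{lem:aut}
Let $\varphi$ be an automorphism of $A$ that fixes the vertex idempotents. After possibly composing $\varphi$ with $\iota$, there are scalars $\lambda_y$ such that $\varphi(y)\equiv\lambda_yy$ modulo $\rad^2A$ for every arrow $y$, and
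\[
\lambda_{a_1}\lambda_{b_1}\lambda_{c_1}=1=\lambda_{a_2}\lambda_{b_2}\lambda_{c_2}.
\]
\end{lemma}

\begin{proof}
The kernel of the product $\langle b_1,b_2\rangle\otimes\langle c_1,c_2\rangle\to\rad^2A/\rad^3A$ is spanned by $b_1\otimes c_1$ and $b_2\otimes c_2$. Up to scalars, these are the only decomposable tensors in the kernel. The same holds for the other two consecutive pairs of arrows. Hence the linear part of $\varphi$ is diagonal, possibly after composing with $\iota$. Then $\varphi(y)-\lambda_yy$ is a combination of alternating paths of length $4$.

Set
\[
p=b_2c_1a_2b_1c_2,\qquad p'=b_1c_2a_1b_2c_1 .
\]
The relation $\partial_{a_1}S=0$ reads $b_1c_1=-p$. The product of $c_1$ with a preceding alternating path of length $4$ either equals $p'$ or contains $b_1c_1$. In the second case it lies in $\rad^8A=0$. The same is true of the product of $b_1$ with a following alternating path of length $4$. Consequently,
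\[
\varphi(b_1)\varphi(c_1)\in-\lambda_{b_1}\lambda_{c_1}\,p+\kk p',\qquad
\varphi(p)=\lambda_{b_2}\lambda_{c_1}\lambda_{a_2}\lambda_{b_1}\lambda_{c_2}\,p .
\]
Since $p$ and $p'$ are linearly independent, we get $\lambda_{a_2}\lambda_{b_2}\lambda_{c_2}=1$. The other equality follows by symmetry.
\end{proof}

\subsection{Two Toda brackets}

\begin{setting}
Let $Q$ consist of two copies of the Markov quiver, the second one written with primes, and one further arrow $x\colon1\to1'$. For $t\in\kk^\times$, let
\[
W_t=tS+S'.
\]
We write $\Gamma_t$ for the Ginzburg DG algebra, $\C_t=\C(Q,W_t)$ for the cluster category, and $T\in\C_t$ for the image of $\Gamma_t$.
\end{setting}

The Jacobian ideal of $W_t$ does not depend on $t$. The Jacobian algebra is
\[
\Lambda=A\oplus A'\oplus(Ae_1\otimes e_{1'}A'),
\]
and it has dimension $36+36+144=216$. Let $\n\subset\Lambda$ be the ideal generated by all the arrows other than $x$.

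The DG algebra $\Gamma_t$ is generated by the arrows $y$ in degree $0$, reversed arrows $y^*$ in degree $-1$, and loops $z_i$ in degree $-2$. Its differential satisfies $dy^*=\partial_yW_t$ and $dz_i=e_i\sum_y[y,y^*]e_i$. In particular, $dx^*=0$ and
\begin{equation}\label{eq:dz}
dz_1=\omega+xx^*,\qquad dz_{1'}=\omega'-x^*x,
\end{equation}
where $\omega=\sum_i(a_ia_i^*-c_i^*c_i)$ and $\omega'$ is its primed copy.

The quotient functor from perfect DG $\Gamma_t$-modules to $\C_t$ induces isomorphisms \cite{Ami09,KY11}
\[
\Lambda=H^0(\Gamma_t)\cong\C_t(T,T),\qquad N_t:=H^{-1}(\Gamma_t)\cong\C_t(T[1],T).
\]
We consider the quotient bimodule
\[
\overline N_t=N_t/(\n N_t+N_t\n).
\]

\begin{lemma}\label{lem:forms}
The following statements hold:
\begin{enumerate}
\item The space $e_{1'}\overline N_te_1$ is spanned by $x^*$.
\item For $n\in\Gamma_t^{-1}$, write $n[p]$ for the coefficient of a path $p$. The formulas
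\[
\kappa(n)=n[xx^*]-n[a_1a_1^*],\qquad\kappa'(n)=n[x^*x]+n[a_1'a_1'^*]
\]
define linear forms on $\overline N_t$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A path of degree $-1$ from $1'$ to $1$ has the form $p'x^*p$, where $p'$ and $p$ are paths in the two copies of the Markov quiver.

(2) The only paths of length at most $2$ that occur in a coboundary of degree $-1$ come from the $dz_i$. Both forms vanish on these by \eqref{eq:dz}.

Next, a cocycle $n$ of degree $-1$ has $n[a_1^*]=0$, since $t\,n[a_1^*]$ is the coefficient of $b_1c_1$ in $dn$. Hence, if $y\neq x$ is an arrow, neither $yn$ nor $ny$ involves $a_1a_1^*$ or $xx^*$. Products of $n$ with longer paths only involve paths of length at least $3$. So $\kappa$ vanishes on $\n N_t+N_t\n$. The argument for $\kappa'$ is the same.
\end{proof}

Let $(u,P,v)$ consist of a row, a square matrix and a column with entries in $\n$, such that $uP=0$ and $Pv=0$. These are three composable morphisms in $\add T$. Their Toda bracket in $\C_t$ is a coset in $N_t$ whose indeterminacy is contained in $uN_t+N_tv$. It therefore defines an element
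\[
\langle u,P,v\rangle_t\in\overline N_t .
\]
Toda brackets agree with Massey products up to a universal sign \cite[\S4.2]{JM}, which we suppress. Thus, after lifting the entries to the path algebra, this element is represented by
\begin{equation}\label{eq:Massey}
uh-h'v,\qquad\text{where }dh=Pv\text{ and }dh'=uP .
\end{equation}

We apply this to
\[
u=\begin{pmatrix}a_1&a_2\end{pmatrix},\qquad
P=\begin{pmatrix}b_1&b_2c_1a_2b_1\\b_1c_2a_1b_2&b_2\end{pmatrix},\qquad
v=\begin{pmatrix}c_1\\c_2\end{pmatrix},
\]
and to the primed copy $(u',P',v')$. The entries of $Pv$ are the $\partial_{a_i}S$, and those of $uP$ are the $\partial_{c_i}S$. Hence we may take $h=t^{-1}(a_i^*)_i$ and $h'=t^{-1}(c_i^*)_i$, and similarly for the primed copy without the factor $t^{-1}$. By \eqref{eq:dz},
\begin{equation}\label{eq:brackets}
\langle u,P,v\rangle_t=-t^{-1}xx^*,\qquad\langle u',P',v'\rangle_t=x^*x .
\end{equation}

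\begin{lemma}\label{lem:transport}
Let $\varphi$ be an automorphism of $\Lambda$ that fixes the vertex idempotents. Suppose that its restrictions to $A$ and $A'$ have diagonal linear parts. Then
\[
\kappa\langle\varphi u,\varphi P,\varphi v\rangle_t=-t^{-1},\qquad
\kappa'\langle\varphi u',\varphi P',\varphi v'\rangle_t=1 .
\]
\end{lemma}

\begin{proof}
Lift the entries of $\varphi u$, $\varphi P$ and $\varphi v$ to the first copy of the Markov quiver. The $i$-th entry of $\varphi(P)\varphi(v)$ lies in the closed Jacobian ideal of $S$, and it equals $\lambda_{b_i}\lambda_{c_i}b_ic_i$ plus longer paths. So we can choose $h$ in \eqref{eq:Massey} without using $x$ or $x^*$. Comparing the terms of length $2$ gives
\[
h_i=t^{-1}\lambda_{b_i}\lambda_{c_i}\,a_i^*+\text{longer paths}.
\]
The same applies to $h'$. By Lemma~\ref{lem:aut}, the representative \eqref{eq:Massey} is therefore $t^{-1}\omega$ plus paths of length at least $3$. The form $\kappa$ takes the value $-t^{-1}$ on it. The second formula is proved in the same way.
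\end{proof}

\subsection{Proof of Theorem~\ref{thm:C}}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Statement (1) was shown above.

(2) Let $G\colon\C_s\to\C_t$ be a triangle equivalence with $G(T)\cong T$. Choose this isomorphism to be compatible with the decompositions into indecomposable summands. Then $G$ induces an automorphism $\varphi$ of $\Lambda$ that permutes the vertex idempotents. It also induces a $\varphi$-semilinear isomorphism $N_s\to N_t$, which we denote by $\varphi$ too.

The arrow $x$ is the only one that does not lie on an oriented cycle. Hence the permutation fixes $1$ and $1'$, and therefore all the vertices. In particular, $\varphi$ preserves $A$, $A'$ and $\n$. The index exchanges on the two copies are automorphisms of $(Q,W_t)$, so they induce autoequivalences of $\C_t$. After composing $G$ with these, we may assume that $\varphi$ is as in Lemma~\ref{lem:transport}.

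There is a scalar $\alpha$ with $\varphi(x)\equiv\alpha x$ modulo $\n$. By Lemma~\ref{lem:forms}(1), there is a scalar $\beta$ with $\varphi(x^*)=\beta x^*$ in $\overline N_t$. Consequently,
\[
\varphi(xx^*)=\alpha\beta\,xx^*,\qquad\varphi(x^*x)=\alpha\beta\,x^*x\qquad\text{in }\overline N_t .
\]
A triangle equivalence preserves Toda brackets. Applying $G$ to the equalities \eqref{eq:brackets} in $\C_s$ gives
\[
\langle\varphi u,\varphi P,\varphi v\rangle_t=-s^{-1}\alpha\beta\,xx^*,\qquad
\langle\varphi u',\varphi P',\varphi v'\rangle_t=\alpha\beta\,x^*x .
\]
We now apply $\kappa$ to the first equality and $\kappa'$ to the second. By Lemma~\ref{lem:transport}, we obtain $t^{-1}=s^{-1}\alpha\beta$ and $1=\alpha\beta$. Hence $s=t$.

(3) Fix $t$. For each $s$ with $\C_s\simeq\C_t$, choose a triangle equivalence $G_s\colon\C_s\to\C_t$. By (2), the cluster tilting objects $G_s(T)\in\C_t$ are pairwise non-isomorphic. A rigid object of $\C_t$ is determined up to isomorphism by its index, which is an element of $\ZZ^6$ \cite[Thm.~2.3]{DK08}. So there are at most countably many such $s$. The last claim of the theorem follows.
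\end{proof}

\begin{remark}
In terms of Theorem~\ref{thm:A}, the potentials $W_t$ correspond to the stable Calabi--Yau structures $t[S]+[S']$ on the fixed algebra $\Lambda$. For the self-injective algebra $A$ alone, rescaling the structure does not change the cluster category, as~\cite{JM} requires. The arrow $x$ imposes no relations on $\Lambda$, but it ties the Serre dualities on the two copies together. The ratio of the two structures thereby becomes an invariant of the pair $(\C_t,T)$.
\end{remark}

\end{document}
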